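\documentclass[a4paper,oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Proj}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\ddc}{dd^c}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{\partial\overline\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\title{Equidistribution of leaves of random holomorphic foliations}
\author{Claude}
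\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $L$ be a positive line bundle on a complex surface $X$. A random holomorphic section of $TX\otimes L^N$ defines a singular foliation of $X$ by Riemann surfaces. For projective $X$ we prove that, almost surely, all the leaves become uniformly distributed with respect to the curvature form of $L$ as $N\to\infty$. In particular, the Forn\ae ss--Sibony harmonic current of a random foliation of degree $d$ on $\Proj^2$ converges to the Fubini--Study form. This is the analogue, for non-compact transcendental curves, of the Shiffman--Zelditch theorem on zeros of random sections. The proof is local, and gives a corresponding result on complete K\"ahler surfaces such as arithmetic quotients. We apply it to Nevanlinna currents and harmonic measures of discs in the leaves.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and related results}

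Shiffman and Zelditch \cite{SZ} proved that the zero divisors of random sections of high powers of a positive line bundle converge, after normalization, to the curvature form. Dinh and Sibony \cite{DS06} estimated the speed, and Dinh, Marinescu and Schmidt \cite{DMS} treated non-compact manifolds. For sections of vector bundles see \cite{BCLM}. All these results concern closed analytic subsets. In this paper we study the solutions of a random holomorphic \emph{differential} equation on a surface. These are in general non-compact curves, of infinite area even when the surface is compact.

The distribution of the leaves of a singular foliation is described by its harmonic currents, that is, the positive $\ddc$-closed currents tangent to it. Berndtsson and Sibony \cite{BS} proved their existence. Forn\ae ss and Sibony \cite{FS05,FS10} showed that a generic foliation of $\Proj^2$ has a unique harmonic current of mass one, and that the averages on every leaf converge to it. Dinh, Nguy\^en and Sibony \cite{DNS22} extended this to compact K\"ahler surfaces.

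These theorems do not say where the mass of the current lies. Even its support is the subject of classical questions: whether every leaf accumulates at a singular point \cite{CLS}, and whether the leaves of a generic foliation are dense, see \cite{DS20}. Loray and Rebelo \cite{LR} constructed open sets of foliations with dense leaves, and Corr\^ea and Reis \cite{CR} open sets for which every leaf accumulates at many singular points. We determine the current asymptotically for most foliations of large degree.

Let $X$ be a connected complex surface and $(L,h^L)$ a Hermitian holomorphic line bundle with $\omega:=\frac{i}{2\pi}R^L>0$. The form $\omega$ gives a volume form and a metric on the holomorphic tangent bundle $TX$. Let $(S^N_l)$ be an orthonormal basis of the space $H^0_{(2)}(X,TX\otimes L^N)$ of holomorphic $L^2$-sections, which may have infinite dimension, and let $P_N$ be its Bergman kernel. We assume that
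\begin{equation}\label{berg}
N^{-2}P_N(x,x)\longrightarrow \mathrm{Id}_{TX}\quad\text{locally uniformly on }X.
\end{equation}
This holds if $X$ is compact, and more generally if $\omega$ is complete with bounded curvature \cite[Th.\,4.1.1, 6.1.1]{MM}. Put
\[
v_N=\sum_l g_lS_l^N,
\]
where the $g_l$ are independent standard complex Gaussians. The series converges locally uniformly almost surely, and the integral curves of $v_N$ are the leaves of our random foliation. We impose no relation between different values of $N$.

\begin{definition}
A positive $(1,1)$-current $T$ is \emph{directed} by a vector field $v=(v_1,v_2)$ if $T\wedge(v_1dz_2-v_2dz_1)=0$ in local coordinates. It is \emph{harmonic} if $\ddc T=0$, where $\ddc=\frac i\pi\ddb$.
\end{definition}

\begin{theorem}\label{main}
Let $X$ be compact. Almost every sequence $(v_N)$ has the following property. If $T_N$ is any harmonic current directed by $v_N$, normalized by $\int_XT_N\wedge\omega=\int_X\omega^2$, then $T_N\to\omega$ in the sense of currents.
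\end{theorem}

\begin{remark}
For $X=\Proj^2$ and $L=\mathcal O(1)$ with its standard metric, $v_N$ defines a foliation of degree $d=N+1$, chosen according to the Fubini--Study measure on the projective space of foliations. Its Forn\ae ss--Sibony current therefore tends to $\omega_{\rm FS}$. The convergence cannot hold in mass norm, since these currents are singular \cite{DDK}. Nor can it hold for all sequences of foliations: for a generic polynomial vector field on $\C^2$ the harmonic current is carried by the line at infinity \cite{DS18}.
\end{remark}

We deduce Theorem \ref{main} from a local statement, which does not require $X$ to be compact and allows the currents to have boundary. Write $\|T\|_U$ for the mass of $T$ on $U$, and
\[
\|\ddc T\|_{U,-1}=\sup\big\{|(T,\ddc\varphi)|:\ \varphi\in C_0^\infty(U),\ \|\varphi\|_{C^1}\le1\big\}.
\]

\begin{theorem}\label{local}
Assume \eqref{berg} and let $U\Subset X$ be open. There are sets of sections $E_N$ such that:
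\begin{enumerate}
\item[(a)] $\Prob(v_N\in E_N)=O(N^{-k})$ for every $k$.
\item[(b)] Along a sequence $N\to\infty$, let $v_N\notin E_N$ and let $T_N$ be positive currents on $U$ directed by $v_N$, with $\|T_N\|_U+\|\ddc T_N\|_{U,-1}$ bounded. Then every limit of $(T_N)$ has the form $h\omega$ with $h\in L^1(U)$.
\end{enumerate}
\end{theorem}

A holomorphic map $\phi$ from the unit disc $\D$ to $X$ has a Green current $G_\phi=\phi_*\big(\log\frac1{|\zeta|}[\D]\big)$, whose mass $(G_\phi,\omega)$ is the Nevanlinna characteristic of $\phi$. The first corollary says that every large disc in every leaf is equidistributed, however slowly its size grows with $N$.

\begin{corollary}\label{discs}
Let $X$ be compact. Almost surely, for every sequence of holomorphic maps $\phi_N:\overline\D\to X$ tangent to $v_N$ with $(G_{\phi_N},\omega)\to\infty$,
\[
\frac{G_{\phi_N}}{(G_{\phi_N},\omega)}\longrightarrow\frac{\omega}{\int_X\omega^2}\,.
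\]
\end{corollary}

The second applies, for instance, to smooth arithmetic quotients of the ball or the bidisc, with $L=K_X$ and the Bergman metric. It says that Brownian motion on any leaf exits a ball asymptotically like Brownian motion on $(X,\omega)$.

\begin{corollary}\label{exit}
Assume \eqref{berg}. Almost surely the following holds. Let $\Omega$ be a ball, relatively compact in a chart. Let $\phi_N:\D\to\Omega$ be holomorphic and tangent to $v_N$, with almost all radial limits in $\partial\Omega$ and $\phi_N(0)\to x\in\Omega$. Then the distributions of the boundary values of $\phi_N$ converge to the harmonic measure of $\Omega$ at $x$ for the Laplacian of $\omega$.
\end{corollary}

The dependence of a harmonic current on $v_N$ is not explicit, and there is no Poincar\'e--Lelong formula for it. We treat the question as a homogenization problem for the Laplacian along the leaves. The passage to a stationary limit through an Aleksandrov-type estimate follows Papanicolaou and Varadhan \cite{PV}; see \cite{BD,GZ} for degenerate random walks. The main difficulty is to identify the limit, since motions on different leaves never meet. For this we localize the energy and self-intersection method of \cite{DNS22,FS05,FS10}. The error of localization is a logarithmic energy. We bound it by showing that otherwise there would be a \emph{closed} stationary current directed by the limiting vector field, and that no such current exists.

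Section \ref{s2} contains the background. In Section \ref{s3} we reduce Theorems \ref{main} and \ref{local} to an isotropy theorem for stationary currents on $\C^2$. Closed stationary currents are excluded in Section \ref{s4}, the deterministic estimates are in Section \ref{s5}, and isotropy is proved in Section \ref{s6}. The corollaries are proved in Section \ref{s7}.

\section{Background on harmonic currents and the Bergman kernel}\label{s2}

We write $B(x,r)$ for balls in $\C^2$, $B_r=B(0,r)$, and $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$. In coordinates we identify a positive current $T$ with the positive Hermitian matrix of measures $A=(A^{jk})$ given by
\[
\Big(T,\,i\sum\varphi_{jk}\,dz_j\wedge d\bar z_k\Big)=\sum\int\varphi_{jk}\,dA^{jk}.
\]
We put $\mu=\tr A$ and $A\cdot\ddb\varphi=\sum A^{jk}\partial_j\db_k\varphi$. Let $b_j=\sum_k\db_kA^{jk}$. Then $A$ is closed if and only if $b=0$, and harmonic if and only if $\sum\partial_jb_j=0$. The mixed determinant
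\[
D(A,A')=\tr A\,\tr A'-\tr(AA')
\]
satisfies $D(A,A)=2\det A$ and $D(\xi\xi^*,\eta\eta^*)=|\xi\wedge\eta|^2$. So $A$ is directed by $v$ if and only if $D(A,vv^*)=0$. Equivalently, $A=\xi\xi^*\mu$ outside the zeros of $v$, where $\xi=v/|v|$.

A zero of $v$ is \emph{hyperbolic} if the eigenvalues of $Dv$ are non-zero and have non-real ratio. By Poincar\'e's theorem $v$ is then diagonal and linear in suitable coordinates. The two axes are its \emph{separatrices}. We use the following known facts.

\begin{proposition}\label{known}
Let $A$ be a harmonic current on an open set of $\C^2$.
\begin{enumerate}
\item[(i)] \cite{Sk} The function $r^{-2}\mu(B(x,r))$ is non-decreasing. In particular $\mu$ has no atoms.
\item[(ii)] \cite[Prop.\,2.3]{DNS12} If $A$ is directed by $v$, then in a flow box with plaques $V_\alpha$ it has the form $\int h_\alpha[V_\alpha]\,d\nu(\alpha)$, where the $h_\alpha$ are positive harmonic functions. If $A$ is closed, one can take $h_\alpha=1$, and $\nu$ is invariant under holonomy.
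\item[(iii)] \cite{Ng} If $A$ is directed by $v$ and gives no mass to the separatrices of a hyperbolic zero $p$, then $\mu(B(p,r))=o(r^2)$ as $r\to0$.
\end{enumerate}
\end{proposition}

Let $\gamma$ be the law of the entire vector field on $\C^2$ whose components are independent copies of $\sum_\alpha g_\alpha z^\alpha/\sqrt{\alpha!}$. We identify fields that differ by a constant factor of modulus one. Then $\C^2$ acts on fields by the translations
\[
(\mathsf t_av)(z)=v(z+a)\,e^{-z\cdot\bar a-|a|^2/2}.
\]
The covariance is $e^{z\cdot\bar z'}\,\mathrm{Id}$, so $\gamma$ is invariant and mixing under translations. It is also invariant under $U(2)$. These objects are attached to the Hermitian form $|z|^2$. A linear change of variables gives a law $\gamma_H$, and translations, for any positive Hermitian form $H$.

The Baire category version of the next lemma is in Firsova \cite{Fi}.

\begin{lemma}\label{generic}
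For $\gamma$-almost every $v$, all zeros are hyperbolic and no leaf contains punctured separatrices of two different zeros.
\end{lemma}
\begin{proof}
The $1$-jet of $v$ at each point is a non-degenerate Gaussian vector, and the jets of non-hyperbolic zeros form a semialgebraic set of real codimension $5>4$. This gives the first assertion.

Suppose a leaf of $v$ connects hyperbolic zeros $p\ne q$. Join $p$ to $q$ along it by a smooth embedded arc $\Gamma$, radial near its ends. For fields near $v$, continue the two separatrices along $\Gamma$ to a transversal at an interior point. The difference $G$ of the two intersection points is a holomorphic function of the field. We claim that $\partial_uG(v)\ne0$ for some polynomial field $u$.

Let $t$ be the complex time on the leaf, and let $Y$ be the first order displacement of either separatrix under the perturbation $u$. The variational equation gives
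\[
\frac d{dt}(v\wedge Y)=(\dv v)(v\wedge Y)+v\wedge u .
\]
The factor $I=\exp(-\int\dv v\,dt)$ and the form $dt$ grow at most like a negative power of the distance to the ends of $\Gamma$. Take $u=Q^ku_0$, where the polynomial $Q$ vanishes at $p$ and $q$ but not on all of $\Gamma$. This perturbation does not change the $(k-1)$-jets of the separatrices. So for large $k$ there are no boundary terms, and $\partial_uG(v)$ is a non-zero multiple of
$\int_\Gamma IQ^k(v\wedge u_0)\,dt$.
Polynomials are dense in the continuous functions on a smooth arc \cite{St}, so this integral is non-zero for some $u_0$. This proves the claim, and by linearity we may take $u$ to be a monomial field.

The function $G$ is determined by two local separatrices and a finite chain of flow boxes. These data persist under perturbation, so by second countability countably many $G$ account for all connections. Each set $\{G=0,\ \partial_uG\neq0\}$ meets every line $v+\C u$ in a countable set. The conditional measures of $\gamma$ on these lines are non-degenerate Gaussians, so the set is null.
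\end{proof}

We now rescale $v_N$. Let $W$ be a ball, relatively compact in a chart on which $L$ has a frame of squared norm $e^{-\psi}$. For $y\in W$ write
\[
\psi(y+z)=2\re \psi_y(z)+H_y(z)+O(|z|^3),
\]
with $\psi_y$ a holomorphic polynomial and $H_y$ Hermitian. Put $r=N^{-1/2}$ and
\[
v_N^y(z)=c_0N^{-1}v_N(y+rz)\,e^{-N\psi_y(rz)} .
\]
By \eqref{berg}, for a suitable absolute constant $c_0$, the covariance of $v_N^y$ converges on the diagonal $z=z'$ to that of $\gamma_{H_y}$. It is holomorphic in $(z,\bar z')$ and locally bounded, so by Montel's theorem it converges everywhere. Thus the law of $v_N^y$ tends to $\gamma_{H_y}$, uniformly in $y$. Moreover $v_N^{y+ra}$ and $\mathsf t_av_N^y$ differ by a deterministic holomorphic factor whose modulus tends to $1$ locally uniformly.

The case $X=\C^2$, $\psi=|z|^2$ satisfies \eqref{berg}. We call it the \emph{flat model}. There $v_N^y=\mathsf t_{y/r}v$, where $v$ has law $\gamma$.

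We measure the degeneracy of a field by
\[
w(v)=\max\Big\{1,\ \sup_{B_6}|v|,\ \frac1{a_1(v)},\ \frac1{a_2(v)}\Big\},
\]
where
\[
a_1(v)=\max_{2\le s\le3}\ \min_{|z|=s}|v(z)|,\qquad
a_2(v)=\min\ \max_{2\le s\le3}\ \min_{|z_1|=s}|v_2(z_1,a)| .
\]
The first minimum in $a_2$ is over all $|a|\le1$ and all unitary coordinate systems.

\begin{definition}
A deterministic sequence of sections $v_N$, with $N\to\infty$, is \emph{typical} on $W$ if $\int_Ww(v_N^y)^{400}dy$ is bounded and if, for $y$ uniformly distributed in $W$, the pair $(y,v_N^y)$ converges in law to $(y,v)$, where $v$ has conditional law $\gamma_{H_y}$.
\end{definition}

A sequence typical on $W$ is typical on every smaller ball.

\begin{lemma}\label{typical}
For each $k$, all large $N$, all $y\in W$ and all $s\geq 1$,
\begin{equation}\label{tail}
\Prob\big(w(v_N^y)>s\big)\le C_ks^{-k}.
\end{equation}
There are sets $E_N$, of probability $O(N^{-k})$ for every $k$, such that every sequence $v_N\notin E_N$ is typical on $W$.
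\end{lemma}
\begin{proof}
By the submean inequality, each moment of $\sup_{B_6}|v_N^y|$ is bounded. So for \eqref{tail} we may assume that this supremum is at most $s^{1/10}$. Fix $n$ distinct radii in $[2,3]$. For large $N$, the values of $v_N^y$ at $n$ points, one on each of the corresponding spheres or circles, have uniformly bounded joint density.

If $a_1<1/s$, each of the $n$ spheres has a point where $|v_N^y|<1/s$. Moving these points to a net of mesh $s^{-1.1}$ changes the values by $O(1/s)$. So this event has probability $O(s^{3.3n-4n})$. For $a_2$ there are $6+n$ real parameters and $n$ small complex numbers, which gives $O(s^{1.1(6+n)-2n})$. As $n$ is arbitrary, \eqref{tail} follows.

For $S\in H^0_{(2)}(X,TX\otimes L^N)$ and fixed $\rho$, the submean inequality gives
\[
\int_W\sup_{B_\rho}|S^y|^2\,dy\lesssim N^{-2}\|S\|_{L^2}^2 .
\]
Let $F(y,v)$ be bounded, continuous, and $\ell$-Lipschitz in $v$ for the supremum norm on $B_\rho$. Then $I_F=\int_WF(y,v_N^y)\,dy$ is an $O(\ell/N)$-Lipschitz function of the Gaussian coefficients. Gaussian concentration \cite[\S4.5]{Bo} gives
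\begin{equation}\label{conc}
\Prob\big(|I_F-\E I_F|>N^{-1/2}\big)\le2e^{-cN/\ell^2}.
\end{equation}
Choose a countable family of such $F$ that determines convergence in law. Include in $E_N$ the events \eqref{conc} for a sufficiently slowly growing number of them. This ensures the required convergence.

Include also the events \eqref{conc} for functions $F_s$ with $1_{\{w>2s\}}\le F_s\le1_{\{w>s\}}$, for dyadic $1\le s\le N^{1/1600}$. Since $a_1,a_2$ are $1$-Lipschitz, we can take $\ell=O(s)$. Outside these events the set $\{y:w(v_N^y)>2s\}$ has measure $O(s^{-401}+N^{-1/2})$. This bounds the integral of $w^{400}$ over $\{w\le N^{1/1600}\}$. By \eqref{tail} and Markov's inequality, the rest of the integral exceeds $1$ with probability $O(N^{-k})$ for every $k$. We add this event to $E_N$.
\end{proof}

\section{Equidistribution on compact sets}\label{s3}

\begin{definition}
A \emph{stationary pair} for $H$ is a random pair $(v,A)$ with translation invariant law, in which $v$ has law $\gamma_H$, $A$ is a harmonic current on $\C^2$ directed by $v$, and $\E\,\mu(B_1)^{5/4}<\infty$. The density of $\E A$ with respect to Lebesgue measure is a constant matrix, the \emph{mean} of the pair. If $H$ is not mentioned, it is $|z|^2$.
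\end{definition}

The current $A$ need not be a function of $v$, and the law of the pair need not be invariant under $U(2)$. Our results follow from the next two theorems. The first is proved in Sections \ref{s4}--\ref{s6}, using the second.

\begin{theorem}\label{iso}
The mean of a stationary pair is a multiple of the identity.
\end{theorem}

\begin{theorem}\label{compact}
Let $(v_N)$ be typical on $W$ and put $r=N^{-1/2}$. Let $A_N$ be positive currents with $\|A_N\|_W+\|\ddc A_N\|_{W,-1}$ bounded. Suppose there are positive measures $\sigma_N$ of mass $O(r)$ such that
\begin{equation}\label{nearly}
D(A_N,uu^*)\le\Big(\sup_{B(\cdot,r)}|u|^2\Big)\sigma_N
\end{equation}
for every local holomorphic multiple $u$ of $v_N$. Let $y$ be uniformly distributed in a ball $W'\Subset W$, and let $A_N^y$ be $r^{-4}$ times the image of the matrix of measures $A_N$ under $z\mapsto(z-y)/r$.

Then, along a subsequence, $(y,v_N^y,A_N^y)$ converges in law to a triple $(y,v,A)$. Conditionally on almost every $y$, $(v,A)$ is a stationary pair for $H_y$. If $c(y)$ is its mean, then $A_N\to c(y)\,dy$ on $W'$ along the subsequence.
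\end{theorem}

The following lemma replaces ellipticity. We denote the least eigenvalue of a Hermitian matrix by $\lambda(\cdot)$.

\begin{lemma}\label{elliptic}
Let $w=w(v)<\infty$, and let $A$ be a positive current on $B_5$ with $D(A,vv^*)\le w^2\sigma$. Then
\[
\mu(B_1)\lesssim w^{12}\big(\lambda(A(B_5))+\sigma(B_5)+\|\ddc A\|_{B_5,-1}\big).
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the quantity in parentheses. Choose unitary coordinates with $A^{22}(B_5)=\lambda(A(B_5))$. Let $\delta$ be a small constant times $w^{-2}$, and let $|a|\le1$. By the definition of $a_2$ and Cauchy's estimate, there is $s\in[2,3]$ such that $|v_2|\ge1/(2w)$ on
\[
Z=\{s\le|z_1|\le s+\delta,\ |z_2-a|\le\delta\}.
\]
Positivity of $A$ gives $|v_2|^2A^{11}\le2D(A,vv^*)+2|v_1|^2A^{22}$. Hence $\mu(Z)\lesssim w^4\Lambda$.

Take $\varphi=f(z_1)\chi(z_2)^2$. Here $f=|z_1|^2$ for $|z_1|\le s$ and $f=0$ for $|z_1|\ge s+\delta$, while $\chi=1$ for $|z_2-a|\le\delta/2$ and $\chi=0$ for $|z_2-a|\ge\delta$. Derivatives of order $l$ are $O(\delta^{-l})$. On $Z$ we have $|A\cdot\ddb\varphi|\lesssim\delta^{-2}\mu$. On $\{|z_1|\le s\}$ the Cauchy--Schwarz inequality gives
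\[
A\cdot\ddb\varphi\ge\tfrac12\chi^2A^{11}-C\delta^{-2}A^{22}.
\]
Since $|\int A\cdot\ddb\varphi|\lesssim\delta^{-1}\Lambda$, we obtain $\int_{|z_1|\le s}\chi^2dA^{11}\lesssim\delta^{-2}w^4\Lambda$. Now sum over $O(\delta^{-2})$ values of $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{compact}]
Fix a ball $W''$ with $W'\Subset W''\Subset W$. By the Hahn--Banach theorem, $\sum\partial_j\db_kA_N^{jk}$ is the sum of a measure and the divergence of a vector measure, both of bounded mass. Rescale $\sigma_N$ in the same way as $A_N$, and put
\[
\eta_\rho(y)=\sigma_N^y(B_\rho)+\|\ddc A_N^y\|_{B_\rho,-1}.
\]
Scaling and Fubini's theorem give, for each fixed $\rho$,
\begin{equation}\label{err}
\int_{W''}\eta_\rho(y)\,dy=O(r).
\end{equation}

We next bound $g(y)=\lambda(A_N^y(B_5))$, using optimal transport as in \cite{Se}. Let $\widetilde A$ be the convolution of $A_N$ with $r^{-4}\kappa(\cdot/r)$, where $\kappa\ge1_{B_5}$ is a test function. Then $\widetilde A\ge g\,\mathrm{Id}$. Let $Y\subset W''$ be a Borel set of Lebesgue measure $|Y|>0$. By the theorem of Brenier and McCann \cite{Br,Mc}, there is a convex function $f$ on $\R^4$ whose gradient takes values in the centred ball of volume $|Y|$ and whose pointwise Hessian has determinant $1$ almost everywhere on $Y$. Thus $\Delta f\ge4\cdot1_Y$ as measures. After subtracting a constant, $|f|+|\nabla f|\lesssim|Y|^{1/4}$ on $W$. For a cut-off $\chi\in C_0^\infty(W)$ equal to $1$ on $W''$, the hypotheses give
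\[
\int_Yg\le\int\chi\,\widetilde A\cdot\ddb f
=\int\widetilde A\cdot\ddb(\chi f)+O(|Y|^{1/4})\lesssim|Y|^{1/4}.
\]
Hence $|\{g>s\}|\lesssim s^{-4/3}$, and $g$ is bounded in $L^{13/10}(W'')$. Write $w=w(v_N^y)$. By H\"older's inequality $w^{12}g$ is bounded in $L^{5/4}(W'')$.

Where $w\le r^{-1/24}$, Lemma \ref{elliptic} gives $\mu_N^y(B_1)\lesssim w^{12}g+r^{-1/2}\eta_5$. The remaining set has measure $O(r^{400/24})$, and on it $\mu_N^y(B_1)\lesssim r^{-4}$. So $\mu_N^y(B_1)$ is at most the sum of a function bounded in $L^{5/4}$ and a function tending to $0$ in $L^1$. By covering, the mass of $A_N^y$ in any fixed ball is uniformly integrable for $y\in W'$.

Therefore the triples are tight, and any limit satisfies $\E\,\mu(B_1)^{5/4}<\infty$. By \eqref{nearly} and \eqref{err}, the limit $A$ is harmonic and directed by $v$. For fixed $a$, the laws of $y$ and $y+ra$ differ by $o(1)$ in total variation. This gives stationarity conditionally on $y$. Finally, for test functions $\varphi$ on $W'$ and $\chi$ on $\C^2$ with $\int\chi=1$,
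\[
\int\varphi\,dA_N=\int_{W'}\varphi(y)\Big(\int\chi\,dA_N^y\Big)dy+o(1).
\]
By uniform integrability the right side tends to $\int\varphi(y)c(y)\,dy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Cover $\overline U$ by finitely many balls $W$, and take the union of the sets $E_N$ of Lemma \ref{typical}. On any ball in $W\cap U$ apply Theorem \ref{compact}, with $\sigma_N=0$, to a convergent subsequence of $(T_N)$. The limit is $c(y)\,dy$. By Theorem \ref{iso}, $c(y)$ is scalar in linear coordinates in which $H_y=|z|^2$. Since $H_y$ is a constant times the Hermitian form of $\omega$ at $y$, the limit is a function times $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $U=X$. By the Borel--Cantelli lemma, almost surely $v_N\notin E_N$ for large $N$. Every limit of $(T_N)$ is then $\ddc$-closed and of the form $h\omega$. As $d\omega=0$, the function $h$ is harmonic, hence constant. The normalization gives $h=1$.
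\end{proof}

\section{Closed stationary currents}\label{s4}

For a stationary pair, the ergodic theorem gives $\mu(B_\rho)=O(\rho^4)$ almost surely as $\rho\to\infty$. The form $\theta$ below expresses the flatness of the normal bundle along the leaves, a classical obstruction to invariant transverse measures; compare \cite{CLS}.

\begin{proposition}\label{closed}
Let $(v,A)$ be a stationary pair such that $A$ is closed outside the zeros of $v$. Then $A=0$ almost surely.
\end{proposition}
\begin{proof}
We first show that $A$ gives no mass to separatrices. For a zero $p$, let $\mathcal L_p$ be the union of the leaves containing its two punctured separatrices. By Lemma \ref{generic} these sets are disjoint. Let $Q$ be the unit cube. Summing over its integer translates and using stationarity, we get
\[
\E\sum_{p\in Q}\mu(\mathcal L_p)=\E\sum_p\mu(\mathcal L_p\cap Q)\le\E\,\mu(Q)<\infty .
\]
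So every $\mathcal L_p$ has finite mass. Suppose $A$ charges a leaf $\mathcal L\subset\mathcal L_p$. By Proposition \ref{known}(ii) it does so with constant weight, and $\mathcal L$ has finite area. By the Skoda--El Mir theorem \cite[Ch.\,III]{De}, $[\mathcal L]$ extends across the zeros to a non-zero positive closed current of finite mass on $\C^2$. This contradicts Proposition \ref{known}(i). Hence Proposition \ref{known}(iii) applies at every zero.

Outside the zeros define
\[
\theta=i\,(\dv v-\bar z\cdot v)\,\frac{\bar v_1dz_1+\bar v_2dz_2}{|v|^2}.
\]
The form attached to $\mathsf t_av$ is the translate of $\theta$. On a leaf with time $t$ we have $\theta=i(\dv v-\bar z\cdot v)\,dt$, so $d\theta=i|v|^2dt\wedge d\bar t$. Therefore $A\wedge d\theta=\mu$, and
\begin{equation}\label{stokes}
\int\chi\,d\mu\lesssim\int|d\chi|\,|\theta|\,d\mu
\end{equation}
for test functions $\chi$ vanishing near the zeros. Cutting off at distance $s$ from a zero $p$ adds $O(s^{-2}\mu(B(p,2s)))=o(1)$ to the right side. So \eqref{stokes} also holds when $\chi$ is constant near each zero.

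We choose $\chi$ so that it varies only where $v$ is not small. For $x\in\Z^4\subset\C^2$ put $w_x=w(\mathsf t_xv)$. By \eqref{tail} and Borel--Cantelli, almost surely $\max_{|x|\le4\rho}w_x^4=O(\rho^{1/2})$. The definition of $a_1$ gives a cut-off $\chi_x$, equal to $1$ on $B(x,2)$ and supported in $B(x,4)$, such that on the support of $d\chi_x$ the field has no zero and $|d\chi_x|+|\theta|\lesssim w_x^2$. Enumerate $\Z^4$. The functions $\psi_x=\chi_x\prod_{x'<x}(1-\chi_{x'})$ form a partition of unity. Let $f$ be a cut-off equal to $1$ on $B_2$ and supported in $B_3$, and put $\chi=\sum_xf(x/\rho)\psi_x$. Then
\[
d\chi(z)=\sum_x\big(f(x/\rho)-f(z/\rho)\big)d\psi_x(z),
\]
so $|d\chi||\theta|=O(\rho^{-1/2})$. By \eqref{stokes}, $\mu(B_\rho)\le C\rho^{-1/2}\mu(B_{4\rho})$ for all large $\rho$. Iterating, and using $\mu(B_\rho)=O(\rho^4)$, we get $\mu=0$.
\end{proof}

\section{Smoothing and self-intersection of harmonic currents}\label{s5}

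This section is deterministic. All currents are defined on $\C^2$ and have polynomial mass growth. Let $p_t(x)=(\pi t)^{-2}e^{-|x|^2/t}$ be the heat kernel of $\Box=\sum\partial_j\db_j$. We put $A_t=A*p_t$, $\tau_t=\tr A_t$ and $b_t=b*p_t$. The first lemma is a local form of the energy identity of Forn\ae ss and Sibony \cite{FS05}.

\begin{lemma}\label{heat}
Let $A$ be a difference of harmonic currents. Then
\begin{equation}\label{identity}
\partial_t\det A_t=2|b_t|^2-2\re\sum_j\partial_j(\tau_tb_t+A_tb_t)_j+\sum_{j,k}\partial_j\db_k(\tau_tA_t^{jk}).
\end{equation}
Consequently, for every real test function $\chi$,
\begin{equation}\label{cacc}
\frac d{dt}\int\chi^2\det A_t\ge\int\chi^2|b_t|^2-C\int\big(|\nabla\chi|^2+|\nabla^2(\chi^2)|\big)|A_t|^2 .
\end{equation}
\end{lemma}
\begin{proof}
We drop $t$ and sum over repeated indices. The polarized Cayley--Hamilton identity for $2\times2$ matrices is
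\[
PA+AP=(\tr P)A+(\tr A)P-D(P,A)\,\mathrm{Id}.
\]
Apply it to the matrix of operators $P^{kj}=\db_k\partial_j$, always acting on the entries of $A$. We have $\tr P=\Box$, $\tr PA=0$, $(PA)^{kl}=\db_k\bar b_l$ and $(AP)^{lj}=\partial_jb_l$. Thus $(\Box\tau)\mathrm{Id}-\Box A=P\tau-PA-AP$. Multiplying by $A$ and taking the trace gives
\[
\partial_t\det A=D(A,\Box A)=A^{jk}\partial_j\db_k\tau-2\re\,(A^{jl}\partial_jb_l).
\]
Now $A^{jl}\partial_jb_l=\partial_j(Ab)_j-|b|^2$. Since $\partial_jb_j=0$, we also have $A^{jk}\partial_j\db_k\tau=\partial_j\db_k(\tau A^{jk})-2\re\partial_j(\tau b_j)$. This proves \eqref{identity}. Integration by parts and Young's inequality give \eqref{cacc}.
\end{proof}

From now on $A$ is harmonic and directed by an entire field $v$ with isolated zeros. Put $m(x)=\int e^{-|x-y|}d\mu(y)$. This function varies by a bounded factor on unit balls. For $t\le2$ we have, using Proposition \ref{known}(i),
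\begin{equation}\label{tau}
\tau_t(x)\lesssim m(x)/t,\qquad\int_{B(x,1)}\tau_t\lesssim m(x).
\end{equation}
If $u$ is a holomorphic multiple of $v$ on $B(x,1)$, the Schwarz lemma gives $|\xi(y)\wedge u(x)|\le2|x-y|\sup_{B(x,1)}|u|$. Hence
\begin{equation}\label{dir}
D(A_t,uu^*)(x)\lesssim t\,\tau_{2t}(x)\sup_{B(x,1)}|u|^2 .
\end{equation}
For $0\le\eps<1$ define
\[
\Pi_\eps=\int_\eps^1\tau_tA_t\,dt,\qquad e_\eps=\tr\Pi_\eps=\int_\eps^1\tau_t^2\,dt,\qquad\beta_\eps=\int_\eps^1|b_t|^2dt .
\]
The function $e_0$ measures the logarithmic energy of $A$ in the direction transverse to the leaves. The next lemma says that the positive current $\Pi_\eps$ is nearly closed wherever $e_\eps$ is large compared with $\beta_\eps$ and $m^2$.

\begin{lemma}\label{box}
Suppose that $|v|\le M$ on $B_1$ and $|v(0)|\ge1/M$. There are $s,C>0$, depending only on $M$, such that for $\varphi\in C_0^\infty(B_s)$, $0<\eps<1$ and $j=1,2$,
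\[
\Big|\sum_k\int\Pi_\eps^{jk}\,\db_k\varphi\Big|^2\le C\|\varphi\|_{C^2}^2\int_{B_1}(e_\eps+m^2)\int_{B_1}(\beta_\eps+m^2).
\]
\end{lemma}
\begin{proof}
Assume $\|\varphi\|_{C^2}\le1$ and put $m_0=m(0)$. Choose a flow box $\Phi:(2\D)^2\to B_1$ centred at $0$, with bounds depending only on $M$, and choose $s$ with $B_s\subset\Phi(\frac14\D^2)$. The plaques are parametrized by $\zeta\mapsto\Phi(\zeta,\alpha)$; put $\Phi'=\partial_\zeta\Phi$. We use $\Phi$ to identify functions on the box with functions of $(\zeta,\alpha)$.

In Proposition \ref{known}(ii) normalize $h_\alpha(0)=1$. By Harnack's inequality $h$ and its $\zeta$-derivatives are bounded on $\D^2$, and $\nu(\D)\lesssim m_0$. For $f$ on $\D^2$ write $[f]=\Phi_*(f\,d^2\zeta\,d\nu)$, and put $h'=\partial_{\bar\zeta}h$. After multiplying $\nu$ by an absolute constant we have, on $\Phi(\D^2)$,
\[
A^{jk}=[h\Phi_j'\overline{\Phi_k'}],\qquad\mu=[h|\Phi'|^2],\qquad b_j=[h'\Phi_j'].
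\]
The last formula follows by integration by parts in $\zeta$. Define
\begin{gather*}
K(a)=\frac1{2\pi}\int_\eps^1e^{-|a|^2/t}\,\frac{dt}t,\\
\langle f,g\rangle=\iiint f(\zeta,\alpha)\overline{g(\zeta,\alpha')}K(\alpha-\alpha')\,d^2\zeta\,d\nu(\alpha)\,d\nu(\alpha').
\end{gather*}
This form is positive semidefinite, because Gaussians are positive definite functions. Since $|a|K(a)$ is bounded, a factor that is Lipschitz in $\alpha$ can be moved from one argument to the other, with conjugation, at the cost $O(m_0^2)$.

Let $f,g$ be bounded and uniformly Lipschitz in $\zeta$, and let $\psi$ be Lipschitz and supported in $\Phi(\frac12\D^2)$. We claim that
\begin{equation}\label{kernel}
\int_\eps^1\!\!\int\psi\,([f]*p_t)\,\overline{([g]*p_t)}\,dx\,dt=\langle\psi|\Phi'|^{-2}f,g\rangle+O(m_0^2).
\end{equation}
First,
\[
\int\psi(x)p_t(x-y)p_t(x-y')\,dx=\big(\psi(y)+O(|y-y'|+\sqrt t)\big)p_{2t}(y-y').
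\]
The error integrates in $t$ to $O(|y-y'|^{-1})$, whose integral over any plaque is bounded. Next, let $y=\Phi(\zeta,\alpha)\in\operatorname{supp}\psi$. Its distance $d$ to the plaque $\alpha'$ is comparable to $|\alpha-\alpha'|$. Replacing that plaque by its tangent plane at the nearest point gives
\begin{multline*}
\int p_{2t}\big(y-\Phi(\zeta',\alpha')\big)g(\zeta',\alpha')\,d^2\zeta'\\
=\frac{g(\zeta,\alpha')}{|\Phi'(\zeta,\alpha)|^2}\,\frac{e^{-d^2/2t}}{2\pi t}+O\Big(\frac{d+\sqrt t}t\,e^{-cd^2/t}\Big).
\end{multline*}
The error has bounded integral in $t$, and $\int_\eps^1(2\pi t)^{-1}e^{-d^2/2t}dt=K(\alpha-\alpha')+O(1)$. This proves \eqref{kernel}.

On $\Phi(\frac12\D^2)$, the part of the current outside the box contributes $O(tm_0)$ to $A_t$ and $b_t$, and the part inside contributes $O(m_0/t)$. So in products the outer part may be discarded at the cost $O(m_0^2)$. Take a cut-off $\psi$ as above, equal to $1$ on $B_s$, and put $g=\overline{\varphi\Phi_j'}\,h$. Then \eqref{kernel} yields
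\begin{align*}
\int\psi^2\beta_\eps&=\langle\psi h',\psi h'\rangle+O(m_0^2),\\
\int|\varphi\xi_j|^2e_\eps&=\langle g,g\rangle+O(m_0^2),\\
\sum_k\int\Pi_\eps^{jk}\db_k\varphi&=\langle h\Phi_j'\,\partial_{\bar\zeta}\varphi,h\rangle+O(m_0^2)=-2\langle\psi h',g\rangle+O(m_0^2).
\end{align*}
For the last equality we integrated by parts in $\zeta$, exchanged $\alpha$ and $\alpha'$ in one of the two resulting terms, and moved Lipschitz factors. The lemma follows from the Cauchy--Schwarz inequality for $\langle\cdot,\cdot\rangle$.
\end{proof}

On compact surfaces the vanishing of the geometric self-intersection is proved in \cite{DNS22,FS10}. We need the following local version.

\begin{lemma}\label{self}
Suppose that all zeros of $v$ are hyperbolic and that $e_0$ is locally integrable. Then $\liminf_{t\to0}\int_B\det A_t=0$ for every ball $B$.
\end{lemma}
\begin{proof}
We show that the average of $\int_B\det A_t$ over $[\eps^2,1]$, for the measure $dt/t$, tends to $0$ with $\eps$. On a compact set without zeros, \eqref{dir} gives
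\[
\det A_t\le\tau_tD(A_t,\xi\xi^*)\lesssim t\,\tau_t\tau_{2t}.
\]
This is integrable for $dx\,dt/t$, so such a set contributes nothing in the limit.

Consider a zero, placed at the origin. The current charges no plaque, since otherwise $\int\tau_t^2\gtrsim1/t$ near that plaque. By Proposition \ref{known}(iii), $\vartheta:=r^{-2}\mu(B_{8r})$ tends to $0$ with $r$. Take $r$ so small that $\vartheta\le1$ and $|v(y)|\asymp|y|$ on $B_{8r}$. By Proposition \ref{known}(i),
\begin{equation}\label{small}
\mu(B(y,s))\lesssim\vartheta s^2\qquad(|y|\le2r,\ s\le6r).
\end{equation}
We have
\[
2\det A_t(x)=\iint p_t(x-y)p_t(x-y')\,|\xi(y)\wedge\xi(y')|^2\,d\mu(y)\,d\mu(y').
\]
For $x\in B_r$, pairs with a point outside $B_{2r}$ contribute $O_r(t)$. After integration in $x$ and $t$, it therefore suffices to prove, with a constant independent of $r$, that
\begin{equation}\label{pairs}
\iint_{B_{2r}\times B_{2r}}\frac{|\xi(y)\wedge\xi(y')|^2}{\max(|y-y'|,\eps)^4}\,d\mu(y)\,d\mu(y')\lesssim\vartheta\,|\log\eps| .
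\end{equation}

We need two estimates. Let $f=\log|F|^2$, where $F$ is a holomorphic map, and let $\chi$ be a cut-off that is constant near the zeros of $F$. Regularization, $\ddc A=0$ and Fatou's lemma give
\[
\int_{F\neq0}\chi\,A\cdot\ddb f\lesssim\int\big(|f||\nabla^2\chi|+|\nabla f||\nabla\chi|\big)d\mu .
\]
With $F=v$ we find that $\kappa:=|\xi\wedge Dv\,\xi|/|v|$ is in $L^2(\mu)$ near $0$. With $F(y)=(y-y')/|y'|$ and \eqref{small} we find
\begin{equation}\label{jensen}
\int_{B(y',|y'|)}\frac{|\xi(y)\wedge(y-y')|^2}{|y-y'|^4}\,d\mu(y)\lesssim\vartheta\qquad(0<|y'|\le2r).
\end{equation}

If $|y-y'|\ge|y|/2$ or $|y|\le\eps$, the integrand of \eqref{pairs} is $O(\max(|y|,|y'|,\eps)^{-4})$. By \eqref{small} and a dyadic decomposition, these pairs contribute $O(\vartheta^2|\log\eps|)$.

For the other pairs, expand $v(y')$ at $y$ and split $y'-y$ into components parallel and orthogonal to $\xi(y)$. This gives
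\[
|\xi(y)\wedge\xi(y')|\lesssim(\kappa(y)+1)|y-y'|+\frac{|\xi(y)\wedge(y-y')|}{|y'|}.
\]
For the first term integrate in $y'$ first. By \eqref{small} its contribution is at most $C\vartheta|\log\eps|\int_{B_{2r}}(\kappa+1)^2d\mu$. For the second integrate in $y$ first, noting that $|y-y'|<|y'|$ and $|y'|>\eps/2$. By \eqref{jensen} its contribution is at most
\[
C\vartheta\int_{\eps/2<|y'|<2r}|y'|^{-2}d\mu(y')\lesssim\vartheta^2|\log\eps|.
\]
This proves \eqref{pairs}. Let $\eps\to0$ and then $r\to0$.
\end{proof}

\section{Isotropy of stationary harmonic currents}\label{s6}

Let $(v,A)$ be a stationary pair. Then $\E\,m(0)^{5/4}<\infty$. The ergodic theorem and Proposition \ref{known}(i) show that almost surely, for $\rho\ge1$,
\begin{equation}\label{growth}
\begin{gathered}
\mu(B_\rho)+\int_{B_\rho}m^{5/4}\lesssim\rho^4,\\
\mu(B(x,s))\lesssim s^2\rho^2\qquad(|x|\le\rho,\ s\le\rho).
\end{gathered}
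\end{equation}
The constants here depend on the realization. In particular $m\lesssim\rho^2$ on $B_\rho$, so
\begin{equation}\label{msq}
\int_{B_\rho}m^2\lesssim\rho^{11/2}.
\end{equation}

\begin{proposition}\label{energy}
For every stationary pair, almost surely $\int_{B_\rho}e_0=o(\rho^6)$ as $\rho\to\infty$. In particular $e_0$ is locally integrable.
\end{proposition}
\begin{proof}
Apply Lemma \ref{typical} to the flat model, with $W=B_3$ and $N=R^2$. By translation invariance and Borel--Cantelli, almost every $v$ has the following property. Along any sequence of integers $R\to\infty$ and points $x\in\Z^4$ with $|x|\le R^{10}$, the family $y\mapsto\mathsf t_{x+Ry}v$ is typical on $B_3$. Fix a realization with this property and with \eqref{growth}.

We claim that for every $\eta>0$, all sufficiently large $R$, all such $x$, and all $0<\eps<1$,
\begin{equation}\label{claim}
\int_{B(x,R)}e_\eps\le\eta\int_{B(x,5R)}e_\eps+R^2\int_{B(x,5R)}m^2 .
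\end{equation}
Suppose this fails along a sequence $(R,x,\eps)$ with $R\to\infty$. Put $Z=\int_{B(x,5R)}e_\eps$. Then
\begin{equation}\label{fail}
\int_{B(x,R)}e_\eps>\eta Z,\qquad\int_{B(x,5R)}m^2<R^{-2}Z .
\end{equation}
Integrate \eqref{cacc} from $\eps$ to $1$, with a cut-off at scale $R$. Since $0\le\det A_1\lesssim m^2$, we get
\begin{equation}\label{beta}
\int_{B(x,3R)}(\det A_\eps+\beta_\eps)\lesssim R^{-2}Z .
\end{equation}
By \eqref{identity},
\[
\sum\partial_j\db_k\Pi_\eps^{jk}=\det A_1-\det A_\eps-2\beta_\eps+\dv J,\qquad|J|\lesssim(e_\eps\beta_\eps)^{1/2}.
\]
On $B(x,3R)$ the first three terms have mass $O(Z/R^2)$, and $J$ has mass $O(Z/R)$.

Let $A_N$ be the image of the matrix of measures $Z^{-1}\Pi_\eps\,dz$ under $z\mapsto(z-x)/R$. We have just shown that $\|A_N\|_{B_3}+\|\ddc A_N\|_{B_3,-1}$ is bounded. By \eqref{tau} and \eqref{dir}, condition \eqref{nearly} holds with $\sigma_N$ the image of $CZ^{-1}m\big(\int_0^1\tau_t\,dt\big)dz$. This measure has mass $O(R^{-2})$ on $B_3$, by \eqref{tau} and \eqref{fail}. So Theorem \ref{compact} applies with $W'=B_2$. Let $(y,\widehat v,\widehat A)$ be the limit triple.

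Here $A_N^y=R^4Z^{-1}\Pi_\eps(x+Ry+\cdot)$. By \eqref{fail} and \eqref{beta}, for each fixed $s$ the quantity
\[
R^4Z^{-1}\int_{B(x+Ry,s)}(\beta_\eps+m^2)
\]
has average $O(R^{-2})$ over $y\in B_2$. By Skorokhod's representation theorem we may assume that these quantities tend to zero, and that the triples converge, almost surely. Near a point where $\widehat v\ne0$, Lemma \ref{box} then applies with uniform constants. Multiplying its inequality by $(R^4/Z)^2$ and passing to the limit, we see that $\widehat A$ is closed outside the zeros of $\widehat v$. By Proposition \ref{closed}, $\widehat A=0$. Hence $A_N\to0$ on $B_2$ along a subsequence. But $\|A_N\|_{B_1}$ is bounded below by \eqref{fail}. This contradiction proves \eqref{claim}.

For large $\rho$ put $R(x)=\lceil(\rho+|x|)^{1/10}\rceil$ and $f(x)=(1+|x|/\rho)^{-20}$. Both vary by bounded factors on $B(x,5R(x))$. So for $a=1$ and $a=5$,
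\[
\sum_{x\in\Z^4}f(x)R(x)^{-4}\,1_{B(x,aR(x))}\asymp f
\]
with absolute constants. Multiply \eqref{claim}, taken at $(R(x),x)$, by $f(x)R(x)^{-4}$ and sum over $x$. We get
\[
\int fe_\eps\le C\eta\int fe_\eps+C\int fR^2m^2 .
\]
The left side is finite for $\eps>0$, by \eqref{tau} and \eqref{msq}. Take $\eta=1/(2C)$ and absorb the first term on the right. By \eqref{msq}, $\int fe_\eps\lesssim\rho^{1/5+11/2}$, uniformly in $\eps$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
By the ergodic theorem there is a random positive semidefinite matrix $c$, invariant under translations, such that almost surely
\begin{equation}\label{erg}
\rho^{-4}\int\varphi(x/\rho)\,dA(x)\longrightarrow c\int\varphi\qquad(\rho\to\infty)
\end{equation}
for all test functions $\varphi$. The mean of the pair is $\E c$. Since $\gamma$ is ergodic, $c$ is independent of $v$.

Fix $g\in U(2)$. The image of $(v,A)$ under $g$ is again a stationary pair. Couple the two pairs so that they have the same field, and so that their currents $A,A'$ are conditionally independent given the field. The triple $(v,A,A')$ is stationary. The matrix $c'$ attached to $A'$ by \eqref{erg} has the law of $gcg^*$ and is independent of $c$. We claim that almost surely
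\begin{equation}\label{lorentz}
\det(c-sc')\ge0\quad\text{for all }s>0 .
\end{equation}

Put $S=A-sA'$, and let $\tau_t$, $m$ and $e_0$ refer to the stationary pair $(v,A+A')$. Then $|S_t|\lesssim\tau_t$ and
\[
\det S_t\ge-sD(A_t,A_t')\ge-s\det(A_t+A_t').
\]
By Lemma \ref{generic} and Proposition \ref{energy}, Lemma \ref{self} applies to $A+A'$. Fix $0<\delta<1$ and a real $\chi\in C_0^\infty(B_1)$ with $\int\chi^2=1$. Integrate \eqref{cacc} for $S$ from $t$ to $\delta\rho^2$, and let $t\to0$ along the sequence given by Lemma \ref{self}. We obtain
\begin{equation}\label{last}
\rho^{-4}\int\chi(x/\rho)^2\det S_{\delta\rho^2}(x)\,dx\ge-C\rho^{-6}\int_0^{\delta\rho^2}\!\!\int_{B_\rho}\tau_t^2\,dx\,dt .
\end{equation}
By \eqref{erg} and \eqref{growth}, $S_{\delta\rho^2}(\rho x)\to c-sc'$ locally uniformly in $x$. So the left side of \eqref{last} tends to $\det(c-sc')$.

On the right side, the range $t\le1$ contributes $o(1)$, by Proposition \ref{energy}. For $1\le t\le\rho^2$, \eqref{growth} gives $\tau_t\lesssim\rho^2/t$ on $B_\rho$. Since $\tau_t=p_{t-1}*\tau_1$ and $\tau_1\lesssim m$, Jensen's inequality and \eqref{growth} also give $\int_{B_\rho}\tau_t^{5/4}\lesssim\rho^4$. Therefore
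\[
\rho^{-6}\int_1^{\delta\rho^2}\!\!\int_{B_\rho}\tau_t^2\,dx\,dt\lesssim\rho^{-2}\int_0^{\delta\rho^2}(\rho^2/t)^{3/4}dt=4\delta^{1/4}.
\]
Letting $\rho\to\infty$ and then $\delta\to0$ proves \eqref{lorentz}.

If $c=0$ almost surely, there is nothing more to prove. Otherwise, on the event that $c$ and $c'$ are both non-zero, take $s=\tr c/\tr c'$. A Hermitian $2\times2$ matrix with zero trace and non-negative determinant is zero, so $c/\tr c=c'/\tr c'$. By independence, $c/\tr c$ equals a deterministic matrix $c_*$ almost surely on $\{c\ne0\}$, and $c_*=gc_*g^*$. As $g$ was arbitrary, $c_*$ is scalar, and so is $\E c$.
\end{proof}

\section{Equidistribution of holomorphic discs in the leaves}\label{s7}

Let $\phi$ be a disc as in Corollary \ref{discs} or \ref{exit}, and let $\sigma_\phi$ be the probability distribution of its boundary values. Jensen's formula reads
\begin{equation}\label{green}
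\ddc G_\phi=\sigma_\phi-\delta_{\phi(0)}.
\end{equation}
If $\phi$ is tangent to $v_N$, then $G_\phi$ is directed by $v_N$. Apply Theorem \ref{local} to an exhaustion of $X$. By Borel--Cantelli, almost surely its conclusion (b) holds on every relatively compact open set.

\begin{proof}[Proof of Corollary \ref{discs}]
The normalized currents have mass one, and by \eqref{green} their $\ddc$ tends to zero in mass. So every limit is $\ddc$-closed and of the form $h\omega$. As in the proof of Theorem \ref{main}, $h$ is constant, and the mass determines it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{exit}]
Jensen's formula for the function $|z|^2$ bounds the masses of the $G_{\phi_N}$. Pass to a subsequence along which $G_{\phi_N}$ converges and $\sigma_{\phi_N}$ tends to a probability measure $\sigma$ on $\partial\Omega$. By Theorem \ref{local}, applied near $\overline\Omega$, the limit current is $h\omega$ with $h$ supported in $\overline\Omega$. By \eqref{green}, $\ddc(h\omega)=\sigma-\delta_x$. If $f$ is harmonic for $\omega$ near $\overline\Omega$, then $\ddc f\wedge\omega=0$, and therefore $\int f\,d\sigma=f(x)$. The restrictions of such functions are dense in $C(\partial\Omega)$, as one sees by solving Dirichlet problems with smooth data on slightly larger balls. Hence $\sigma$ is the harmonic measure of $\Omega$ at $x$.
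\end{proof}

\end{document}
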